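# The Optimal Exponent for Testing Pattern Freeness Is Two

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $\pi$ be a permutation of $[k]$. A function $f:[n]\to\mathbb R$ is $\pi$-free if no $k$ of its entries are ordered as $\pi$. We study how many adaptive queries are needed to distinguish $\pi$-free functions from those that are $\varepsilon$-far from $\pi$-free, for constant $k$ and $\varepsilon$. The best published bounds for general patterns are $n^{o(1)}$, due to Newman and Varma, and $\Omega(\log n)$, inherited from monotonicity testing.

We show that for every $\eta>0$, every pattern has a one-sided error tester making $O((\log n)^{2+\eta})$ queries. We also show that the exponent $2$ cannot be lowered. Every pattern that contains a certain fixed permutation, depending only on $\eta$, requires $\Omega((\log n)^{2-\eta})$ queries, even with two-sided error. This applies to almost all long patterns, and it is the first superlogarithmic adaptive lower bound for the problem.

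## 1 Introduction

A *$\pi$-appearance* in $f:[n]\to\mathbb R$ is a sequence of indices $i_1<\dots<i_k$ whose values are distinct and ordered as $\pi(1),\dots,\pi(k)$. A function with no $\pi$-appearance is *$\pi$-free*. It is *$\varepsilon$-far* from $\pi$-free if at least $\varepsilon n$ values must be changed to make it $\pi$-free. An $\varepsilon$-tester queries $f$ and distinguishes these two cases with probability at least $2/3$. It has one-sided error if it always accepts $\pi$-free functions.

Newman, Rabinovich, Rajendraprasad and Sohler [NRRS19] introduced this problem as a generalization of monotonicity testing. They gave polylogarithmic testers for monotone patterns and for patterns of length $3$, and conjectured that every pattern has one. For monotone patterns, the work of Ben-Eliezer, Canonne, Letzter and Waingarten [BCLW19] and of Ben-Eliezer, Letzter and Waingarten [BLW22] led to an $O(\log n)$-query tester. This matches the lower bound of Fischer [Fis04]. For $(1,3,2)$, Zhang [Zha20] gave an $O(\log^4 n)$-query tester.

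For general patterns, Ben-Eliezer and Canonne [BC18] showed that the worst-case complexity of nonadaptive one-sided testing is $\Theta(n^{1-1/(k-1)})$. Newman and Varma [NV24] used adaptivity to obtain $n^{O(1/\log\log\log n)}$ queries. They posed the true asymptotic complexity as their major open question, conjectured that it is polylogarithmic, and raised the problem of proving any adaptive lower bound beyond $\Omega(\log n)$.

### 1.1 Our results

We show that one power of $\log n$ suffices for all patterns, and we determine that power.

**Theorem 1.1.** *For every permutation $\pi$ and all $\varepsilon,\eta\in(0,1)$, there is an adaptive one-sided error $\varepsilon$-tester for $\pi$-freeness of functions $f:[n]\to\mathbb R$ that makes $O_{\pi,\varepsilon,\eta}((\log n)^{2+\eta})$ queries.*

**Theorem 1.2.** *For every $\eta>0$ there is a permutation $\sigma_\eta$ such that, if $\pi$ has length $k$ and contains $\sigma_\eta$, then every adaptive two-sided error $\frac1{4k}$-tester for $\pi$-freeness makes $\Omega((\log n)^{2-\eta})$ queries. For all but a $2^{-\Omega(k)}$ fraction of the patterns of length $k$, the bound holds with $\eta=O(1/\log k)$.*

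Thus the $O(\log n)$ bound for monotone patterns fails for almost every long pattern. Combining Theorem 1.1 with the reduction of Chandramouleeswaran, Mishra and Varma [CMV26] also allows $n$ to be replaced by a given bound on the number of distinct values.

### 1.2 Discussion of our techniques

**The tester.** We take two ideas from [NV24]. The first is to grid the points $(x,f(x))$ and use the Marcus–Tardos theorem to keep the grid sparse. The second is that pieces of an appearance that share no row or column can be found separately and then combined.

We first construct a tree of boxes in which each box overlaps few others. It resembles the decomposition of Guillemot and Marx [GM14], which underlies twin-width [BKTW22]. Their decomposition is built bottom-up from the entire input. Ours is explored top-down, at a cost of about $\log n$ queries per box.

We then find an appearance while visiting about $\log n$ boxes. The difficulty is that the legs of an appearance separate at unknown levels, and each guess of a level would cost a factor of $\log n$. We locate such a level in a constant number of increasingly precise stages. While exploring a candidate, we also search recursively for each of its pieces, and abandon it as soon as one of these searches fails. A useless candidate therefore costs little more than its most easily refuted piece.

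**The lower bound.** We hide the two parts of each appearance in two halves of the array, at nearly equal values. Inputs that share a range of values occasionally exchange partners. We add a $1/N$ rate of fake exchanges, in which the old partner is lost and no new one exists. About $N$ rounds of these destroy most partnerships, but detecting them takes about $N^2$ observations. This lets us multiply the cost of finding a designated pair of partners by about $N^2$, while multiplying $\log n$ by only about $N$. Iterating drives the exponent to $2$.

### 1.3 Open directions

Our results do not determine the exponent of an individual pattern. We do not know the shortest pattern that needs $\omega(\log n)$ queries, or whether $O(\log^2 n)$ queries always suffice. Our hard inputs are not permutations of $[n]$, and that restricted case may be easier.

**Organization.** Section 2 contains preliminaries. Section 3 constructs the tree of boxes, and Section 4 proves Theorem 1.1. Section 5 proves Theorem 1.2 and can be read independently.

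## 2 Preliminaries and discussion

We view $f$ as the set of *points* $(x,f(x))$. The points of an appearance are its *legs*, numbered from left to right. A *matching* is a family of pairwise disjoint appearances. We assume $k\ge2$ and use three known facts.

* **Matchings** [NV24, Section 2.1]. If $f$ is $\varepsilon$-far from $\pi$-free, it has a matching of size at least $\varepsilon n/k$.
* **Marcus–Tardos** [MT04]. There is an integer $\kappa=\kappa(k)$ such that, for any $p\ge1$ disjoint index intervals and $e\ge1$ disjoint value intervals, a $\pi$-free point set meets fewer than $\kappa\max(p,e)$ of the $pe$ resulting rectangles.
* **Nets** [HW87]. With probability $1-\zeta$, a sample of $O(\delta^{-1}\log(1/(\delta\zeta)))$ independent points from a planar distribution meets every axis-parallel rectangle of measure at least $\delta$.

### 2.1 Repeated values

**Claim 2.1.** *To prove Theorem 1.1, it suffices, for every pattern, to find an appearance within the stated query bound in a one-to-one function that has a matching of size $\Omega(n)$.*

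*Proof.* Replace each entry $f(x)$ by the $k$ entries $(f(x),-i,x)$, $i=1,\dots,k$, compared lexicographically. Replace each entry of $\pi$ by a decreasing run of $k$ consecutive values, obtaining $\pi^*$. Disjoint $\pi$-appearances give disjoint $\pi^*$-appearances.

Conversely, take a $\pi^*$-appearance. Within a run, the pairs $(f(x),-i)$ strictly decrease. Different runs occupy ordered ranges of pairs that can share only endpoints. Hence any $t\le k$ runs contain at least $t(k-1)+1>(t-1)k$ distinct pairs, and so at least $t$ distinct values of $f$. By Hall's theorem we can choose one entry from each run with all $f$-values distinct. These entries give a $\pi$-appearance in $f$. ∎

### 2.2 Parameters of the tester

In Sections 3 and 4, $f$ is one-to-one and $n$ is large. Put
$$\ell=\log_2 n,\qquad B=\lceil \ell^{1/r}\rceil,\qquad b=\lceil B^{\gamma}\rceil,$$
where $r$ is a large integer constant and $\gamma>0$ is a small constant, chosen last.

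We write $x\lesssim y$ if $x\le b^Cy$ for an exponent $C$ that depends **only on $k$ and $r$**. Constants in $O(\cdot)$ may also depend on $\varepsilon$ and $\gamma$; they are at most $b$ for large $n$. Only finitely many exponents $C$ occur, so we can choose $\gamma$ to make all the factors $b^C$ at most $B^{1/10}$. In particular, $x\lesssim y$ implies $x\le o(B)\,y$.

We pad the domain with indices that carry no point, so that its size, again denoted $n$, equals $b^D$. Then $D<\ell\le B^r$, and $f$ has a matching of size at least $n/b^2$.

## 3 Gridding

A *box* is the product of an index interval, its *range*, and a value interval. Its *width* is the size of its range. Two boxes *overlap* if their projections intersect on at least one axis.

**Lemma 3.1.** *There is a random rooted tree of boxes, with levels $0,\dots,D$ and root $[n]\times\mathbb R$, and a random set of* lucky *points, with the following properties.*

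1. *Each box lies in its parent. Boxes of one level are disjoint, and those of level $D$ are single points of $f$.*
2. *Each box has $\lesssim1$ children and overlaps $\lesssim1$ boxes of its level.*
3. *Once a box has been computed, its children can be computed with $\lesssim\ell$ queries.*
4. *There is a procedure that takes a point, makes $\lesssim\ell^2$ queries, and finds a $\pi$-appearance if the point is lucky.*
5. *With probability $1-o(1)$, all but $n/b^3$ points are lucky or are boxes of level $D$.*

### 3.1 Strips

Fix an even constant $R\ge2$ with $b^R\ge\ell^3$. For each *grade* $g=0,\dots,R$ we build a tree of *strips*, with levels $0,\dots,D$. Strips of even grade are vertical, and those of odd grade are horizontal. Each root is $[n]\times\mathbb R$.

A strip $L$ of grade $g\ge1$ has a *list* $\mathcal N(L)$ of at most $\kappa$ strips of grade $g-1$ and of the same level. A root lists the root of the preceding grade.

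Every strip also has a *sample* $\Sigma(L)$. For grade $0$, it consists of the points at $s\lesssim\ell$ random indices of $L$. We choose $s$ so that, with probability $1-\ell^{-3}$, the sample is a net for $\delta=1/(b^6\ell)$. For higher grades,
$$\Sigma(L)=L\cap\bigcup_{L'\in\mathcal N(L)}\Sigma(L').$$
Samples are drawn when first needed and then remembered. A strip is *witnessing* if its sample contains a $\pi$-appearance. A point is *lucky* if it lies in a witnessing strip.

> **Algorithm 1: Refine($L$).**
> 1. If $L$ is witnessing, give it no children and stop.
> 2. If $L$ has grade $0$, divide it into $b$ equal children and stop.
> 3. Take the points of $L\cap\Sigma(L')$ for all non-witnessing $L'\in\mathcal N(L)$. Label each by the child of $L'$ that contains it.
> 4. Scan these points by index if $L$ is vertical, and by value otherwise. Cut $L$ whenever the current piece has collected $\kappa$ distinct labels. The pieces are the children of $L$, and the labels in a piece form its list.

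**Claim 3.2.** *Each strip has $O(b)$ children, and there are $O(b^j)$ strips of level $j$.*

*Proof.* Suppose that Step 3 produces $e(L)$ distinct labels and that Step 4 produces $p\ge1$ pieces with $\kappa$ labels each. Marcus–Tardos gives $\kappa p<\kappa\max(p,e(L))$, so $p<e(L)$. Hence $L$ always has at most $e(L)+1$ children. The first assertion follows by induction on the grade.

Let $n_{g,j}$ be the number of strips of grade $g$ and level $j$. Consider a non-witnessing strip $L'$ of grade $g-1$. Apply Marcus–Tardos to $\Sigma(L')$, with the children of $L'$ on one axis and the strips that list $L'$ on the other. Summing over $L'$ bounds $\sum_Le(L)$ and gives
$$n_{g,j+1}\le n_{g,j}+\kappa\,(n_{g-1,j+1}+\kappa\, n_{g,j}).$$
Since $b\ge2(1+\kappa^2)$, induction yields $n_{g,j}\le(2\kappa)^gb^j$. ∎

A point is *tracked* if, at every level, it lies in strips $L_0,\dots,L_R$ of grades $0,\dots,R$ with $L_{g-1}\in\mathcal N(L_g)$ for all $g\ge1$.

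**Claim 3.3.** *The expected number of points that are neither lucky nor tracked is $O(n/b^4)$.*

*Proof.* An unlucky point lies in a strip of every grade and level. Suppose that the list condition holds for its strips $L_0,\dots,L_R$ at level $j$, but that $L'_{g-1}\notin\mathcal N(L'_g)$ for its strips at level $j+1$. The point lies in the rectangle
$$L'_g\cap L'_{g-1}\cap L_{g-2}\cap\dots\cap L_0 .$$
This rectangle misses $\Sigma(L_0)$. Indeed, a sample point in it would belong to $\Sigma(L_{g-1})$ and would put $L'_{g-1}$ on the list of $L'_g$.

By Claim 3.2 there are $O(b^{j+2})$ such rectangles: $O(b^{j+1})$ choices of $L'_g$, then $O(b)$ of $L'_{g-1}$, then $O(1)$ of the rest. When $\Sigma(L_0)$ is a net, the rectangle has at most $\delta n/b^j$ points. Grade-$0$ strips whose samples are not nets contain at most $n/\ell^3$ points per level in expectation. Summing over the levels gives $O(\ell\delta b^2n+n/\ell^2)=O(n/b^4)$. ∎

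### 3.2 Boxes

*Proof of Lemma 3.1.* A box of level $j$ is a nonempty intersection $L_0\cap\dots\cap L_R$, where $L_g$ has grade $g$ and level $\max(j-g,0)$, subject to three conditions:

* (i) for each $g\ge1$, either $L_{g-1}$ or its parent belongs to $\mathcal N(L_g)$;
* (ii) $L_0\subseteq L_R$;
* (iii) if $j>0$, the intersection lies in a box of level $j-1$.

At level $D$ the width is $1$. There we shrink each box to its point, discarding it if it has none. Item 1 is immediate.

Boxes of one level with intersecting ranges have the same even strips. By (i), there are then $O(b)$ choices for each odd strip. This leaves $O(b)$ choices for each endpoint of the value interval, and hence $O(b^2)$ boxes. The same argument applies to intersecting value intervals, since by (ii) the range is determined by $L_0,L_2,\dots,L_{R-2}$. Similarly, each of the four boundary coordinates of a child has $O(b)$ choices. This proves item 2.

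Store each strip with its list, the lists of the strips on it, and so on. Refining a strip then needs only the samples of $O(1)$ strips of grade $0$. This proves item 3. Following a point down all the trees of strips proves item 4.

The strips of a tracked point satisfy (i). They can violate (ii) only if $j>R$ and $L_0$ contains an endpoint of one of the $O(b^{j-R})$ strips of grade $R$ and level $j-R$. This affects $O(n/b^R)$ points per level. Claim 3.3 and Markov's inequality give item 5. ∎

## 4 Testing in the tree of boxes

Fix the tree of boxes. A *step* is a query to $f$ or a computation of the children of a box. Suppose that $f$ has a matching of size $n/b^3$ whose legs are boxes of level $D$. We will find an appearance in $B^{O(k^3)}\ell$ steps.

### 4.1 Tuples and splits

For an appearance in the matching and a level $j$, join two legs if their level-$j$ boxes overlap. As $j$ grows, edges only disappear. The connected components, over all levels, therefore form a laminar family $\mathcal L$ on $[k]$ that contains $[k]$ and all singletons.

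There are $O(1)$ possible families, and the tester tries them all. Fix one that is shared by a matching $M$ of size at least $n/b^4$. The *parts* of $S\in\mathcal L$ are its maximal proper subsets in $\mathcal L$.

An *$S$-tuple* assigns boxes of a common level to the legs in $S$. Its parent is obtained by replacing each box by its parent. Its range and its width $\operatorname{wd}$ are those of the box of its first leg. A *witness* for it is an appearance of the subpattern $\pi|_S$ with each leg in the assigned box. Its *sides* are its restrictions to the parts of $S$.

An $S$-tuple is *live* if its overlap graph is connected on every $S'\in\mathcal L$ with $S'\subseteq S$. For $|S|\ge2$, a *split* is a child of a live $S$-tuple such that

* all its sides are live, and
* boxes from different parts do not overlap and are ordered, on both axes, as $\pi$ requires.

The following is the recombination principle of [NV24].

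**Observation 4.1.** *Any witnesses for the sides of a split together form a witness for the split.*

The live $S$-tuples and the splits form a tree $\mathcal T_S$, in which splits are leaves. For $|S|\ge2$, each member of $M$ follows a path in $\mathcal T_S$ from the root to a split. By Lemma 3.1, each box occurs in $\lesssim1$ nodes of $\mathcal T_S$. Each index lies in the ranges of $\lesssim1$ nodes per level, so the total width of $\mathcal T_S$ is $\lesssim n\ell$.

We regard a node as lying below itself. For a nonnegative function $F$ on live tuples, put
$$\widehat F(\sigma)=\max_j\ \sum\{F(\sigma'):\ \sigma'\text{ is live, below }\sigma,\text{ and of level }j\}.$$

**Theorem 4.2.** *Let $S\in\mathcal L$ and let $a=O(k^2)$ be a positive integer. There are*

* *a bound $T=B^c\ell$, where $c$ depends only on $\mathcal L$, $S$ and $a$;*
* *a procedure $\mathsf{Find}_S(\sigma,\lambda)$, for live $\sigma$ and $\lambda>0$, that returns a witness for $\sigma$ or fails, within $T$ steps;*
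* *a function $U$ on live tuples, and an ancestor-closed set of* good *live tuples,*

*for which the following hold. Here $t(\sigma)=\sup_\lambda\lambda\cdot\mathbb E[\text{steps of }\mathsf{Find}_S(\sigma,\lambda)]$.*

* **(P1)** *$U(\sigma)$ is at least the number of members of $M$ passing through $\sigma$, and at most $\operatorname{wd}(\sigma)$. The procedure succeeds with probability $\lesssim U(\sigma)/\lambda$.*
* **(P2)** *$\widehat U(\sigma)\le B^{2|S|}U(\sigma)$.*
* **(P3)** *If $\sigma$ is good, then $t(\sigma)\le T\,U(\sigma)$, and the procedure succeeds with probability $1-o(1)$ for every $\lambda\le U(\sigma)$.*
* **(P4)** *The set $\partial_S$ of topmost live tuples that are not good satisfies $\sum_{\partial_S}U\le n/B^a$ and $\sum_{\partial_S}\widehat t\le Tn$.*

The function $U$ measures the supply of witnesses, and $\lambda$ is a guess of it. Neither $U$ nor goodness is known to the procedure.

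### 4.2 The algorithm

We prove Theorem 4.2 by induction on $|S|$.

**Base case.** If $|S|=1$, then $\sigma$ is a box. Let $U(\sigma)$ be its number of points, and put $T=B^{a+2}\ell$. The procedure queries a Poisson number, with mean $b\operatorname{wd}(\sigma)/\lambda$, of random indices in the range. It stops at the first point of $\sigma$, or after $T$ steps. Thus $t\le b\operatorname{wd}$, and (P1) and (P2) are immediate.

Call $\sigma$ good if $\operatorname{wd}\le B^{a+1}\ell\,U$ holds at $\sigma$ and at all its ancestors. This gives (P3). For (P4), use $U<\operatorname{wd}/(B^{a+1}\ell)$ on $\partial_S$, the bound $\widehat t\lesssim\operatorname{wd}$, and the bound on the total width.

**General case.** Apply the theorem to the parts of $S$ with parameter $a'=a+2k+3$. Let $T'$ be the largest of their step bounds. Put
$$Z=B^{a+3},\qquad A=b^{C_1},\qquad T_{-1}=ZT',\qquad T_i=b^{C_2}T_{i-1}\quad(0\le i\le r),$$
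where $C_1$, and then $C_2$, are large in terms of $k$ and $r$.

The *$i$-period* of a level $j$ is the set of levels $j'$ with $\lfloor j'/B^i\rfloor=\lfloor j/B^i\rfloor$. A *task* is a pair $u=(\tau,i)$, where either $\tau$ is live and $0\le i\le r$, or $\tau$ is a split and $i=-1$. If $\tau$ has level $j$, the *subtasks* of $u$ are as follows.

* For $i\ge1$, they are the pairs $(\tau',i-1)$ with $\tau'$ live and below $\tau$, whose level is either $j$ or a multiple of $B^{i-1}$ in the $i$-period of $j$. At most $B$ levels qualify.
* For $i=0$, they are the pairs $(\tau',-1)$ with $\tau'$ a split and a child of $\tau$.
* For $i=-1$, there are none.

Repeatedly replacing tasks by their subtasks is called *unfolding*. In the unfolding of $(\tau,r)$, a task $(\tau',i)$ with $i\ge0$ lies at the first level of its $i$-period that is at least $j$. Consequently no task occurs twice, and every split below $\tau$ is reached exactly once.

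> **Algorithm 2: Solve($u,\lambda$)**, for $u=(\tau,i)$.
> 1. Run the following processes in round-robin order, one step at a time: $\mathsf{Find}(\sigma,\lambda)$ for each side $\sigma$ of $\tau$, and, if $i\ge0$, $\mathsf{Search}(u,\lambda)$.
> 2. Fail as soon as one process fails, or when $T_i$ steps have been used.
> 3. If all succeed, return the witness from $\mathsf{Search}$. If $i=-1$, return the union of the witnesses for the sides instead.

> **Algorithm 3: Search($u,\lambda$).**
> Perform one round for each integer power of two $\lambda'\in(\lambda/2,n^2]$, in decreasing order. In a round, for each possible level $j'$ of a subtask and each $h\in\{0,\dots,b\}$:
> 1. Select each index $x$ in the range of $\tau$ a Poisson number of times, with mean $A2^{-h}/\lambda'$.
> 2. For each selection, walk from $\tau$ down to level $j'$ through the nodes of $\mathcal T_S$ whose ranges contain $x$.
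> 3. For each subtask $v$ reached at level $j'$, call $\mathsf{Solve}(v,2^{-h}\operatorname{wd}(v))$.
>
> Return the first witness found. Fail if none is found.

Each selection is charged at least one step, and all calls use fresh randomness. Define $\mathsf{Find}_S(\tau,\lambda)=\mathsf{Solve}((\tau,r),\lambda)$.

### 4.3 Proof of correctness

Below, $\sigma$ ranges over the sides of a task $u=(\tau,i)$, and $v$ over its subtasks. Define
$$U(u)=\min\Big(\min_\sigma U(\sigma),\ \sum_vU(v)\Big),$$
omitting the sum when $i=-1$. Put $U(\tau)=U(\tau,r)$.

Define $t(u)$ for $\mathsf{Solve}$ as $t$ was defined for $\mathsf{Find}$. Let $w(u)$ be the total width of the live nodes below $\tau$ in the $i$-period of its level, with $w(u)=0$ when $i=-1$.

**Claim 4.3.** *Property (P1) holds. Moreover,*
$$t(u)\lesssim t(\sigma)+T_i\,U(\sigma)\quad\text{for each side }\sigma,\tag{1}$$
$$t(u)\lesssim B\,w(u)+\sum_v\big(t(v)+T_i\,U(v)\big)\quad\text{if }i\ge0.\tag{2}$$
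*The hidden factors do not depend on $C_2$.*

*Proof.* By induction on $i$, $U(u)$ is at least the number of members of $M$ whose split occurs in the unfolding of $u$. The side containing the first leg gives $U(u)\le\operatorname{wd}(\tau)$.

In round $\lambda'$, a subtask $v$ is called with a given parameter $\mu=2^{-h}\operatorname{wd}(v)$ at most $A\mu/\lambda'$ times in expectation. Summing over $h$ and over rounds, the expected number of steps of $\mathsf{Search}$ up to the end of round $\lambda'$ is
$$\lesssim\Big(B\,w(u)+\sum_vt(v)\Big)\Big/\lambda'.\tag{3}$$
The same summation and induction show that $\mathsf{Search}$ succeeds with probability $\lesssim\sum_vU(v)/\lambda$. Since $\mathsf{Solve}$ needs all its processes to succeed, it succeeds with probability $\lesssim U(u)/\lambda$.

Finally, consider any one process, run on its own. If it fails, then $\mathsf{Solve}$ takes at most $k+1$ times as many steps as that process. Otherwise $\mathsf{Solve}$ takes at most $T_i$ steps. This gives (1) and (2). ∎

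Let $\mathcal K$ be an antichain in $\mathcal T_S$, with a part of $S$ chosen for each $\rho\in\mathcal K$. For $\tau'$ below $\rho$, let $s(\tau')$ be its restriction to that part. Each side belongs to $\lesssim1$ nodes. Hence, for every level $j$ and every nonnegative $F$,
$$\sum_{\tau'\text{ below }\rho,\text{ of level }j}F(s(\tau'))\lesssim\widehat F(s(\rho)).\tag{4}$$

**Claim 4.4.** *Let $\tau$ be live and below no member of $\mathcal K$. Unfold $(\tau,r)$, stopping at tasks whose tuples lie below a member of $\mathcal K$. The sum of $F(s(\tau'))$ over the stopped tasks $(\tau',i)$ is*
$$\lesssim B\sum_{\rho\in\mathcal K\text{ below }\tau}\widehat F(s(\rho)).$$

*Proof.* Let $(\tau',i)$ be stopped below $\rho$. Then $\rho$ lies strictly below the tuple of the parent task. So either $\tau'=\rho$, or the level of $\tau'$ is a multiple of $B^i$ in the $(i+1)$-period of the level of $\rho$. For each $\rho$, this leaves $O(B)$ choices of $i$ and the level. Apply (4) to each. ∎

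**Claim 4.5.** *Property (P2) holds.*

*Proof.* Unfold $(\tau,r)$, stopping wherever a side attains the minimum that defines $U$. Keep the topmost tuples at which we stopped, with these sides. We obtain an antichain $\mathcal K$ with $\sum_{\rho\in\mathcal K}U(s(\rho))\le U(\tau)$. Every split below $\tau$ lies below a member of $\mathcal K$.

Consider the live tuples $\tau'$ of one level below $\tau$. For those below a member of $\mathcal K$, use $U(\tau')\le U(s(\tau'))$ and (4). For each of the others, unfold $(\tau',r)$ using $U(u)\le\sum_vU(v)$, and apply Claim 4.4. A member of $\mathcal K$ lies below at most one such $\tau'$. By (P2) for the parts,
$$\widehat U(\tau)\lesssim B\sum_{\rho\in\mathcal K}\widehat U(s(\rho))\le B^{2|S|-1}U(\tau).\qquad∎$$

We now account for wasted work. A node of $\mathcal T_S$, or a task on it, is *doomed* if one of its sides is not good. Descendants of doomed nodes are doomed. From now on, $\mathcal K$ is the set of topmost doomed nodes, each with a chosen side that is not good. That side belongs to $\partial_{S'}$ for the corresponding part $S'$.

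Put $F=t/T'+ZU$ on the live tuples of the parts. Define the *waste* of $u=(\tau,i)$ by
$$\omega(u)=\begin{cases}F(s(\tau))&\text{if $u$ is doomed},\\[2pt] B\,w(u)/T'+\sum_v\omega(v)&\text{otherwise.}\end{cases}$$
A doomed task satisfies $\omega(u)\ge Z\,U(u)$.

**Claim 4.6.** *Every task satisfies $t(u)\lesssim T_i\,(\omega(u)/Z+U(u))$, with a hidden factor independent of $C_2$.*

*Proof.* Recall that $T'\le T_i/Z$. If $u$ is doomed, apply (1) to $s(\tau)$. Otherwise its sides are good. If a side attains $U(u)$, apply (1) and (P3) to that side. In the remaining case $U(u)=\sum_vU(v)$, and we apply (2) and induction on $i$. ∎

**Claim 4.7.** *If $\omega(u)<2^{-i-1}Z\,U(u)$ and $\lambda\le U(u)$, then $\mathsf{Solve}(u,\lambda)$ succeeds with probability $1-o(1)$.*

*Proof.* The task is not doomed. By (P3), all its sides succeed with probability $1-o(1)$, using at most $kT'\le T_i/2$ steps. This settles $i=-1$.

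Let $i\ge0$ and put $V=\sum_vU(v)$, so that $\lambda\le U(u)\le V\le n^2$. We discard two kinds of subtasks.

* Those with $\omega(v)\ge2^{-i}Z\,U(v)$ contribute less than $V/2$ to $V$.
* Those with $U(v)<2^{-b}\operatorname{wd}(v)$ contribute $\lesssim2^{-b}w(u)\le2^{-b}T'ZV$. This contribution is $o(V)$, since $T'Z=\ell^{O(1)}$.

The remaining subtasks contribute at least $V/4$. Each has an allowed parameter $\mu\in(U(v)/2,U(v)]$. By induction, a call with this parameter succeeds with probability $1-o(1)$.

Consider the round $\lambda'\in(V/2,V]$. Its selections generate at least $A/8$ such calls in expectation, and one selection generates $\lesssim1$ of them. For large $C_1$, the number of selections that generate such a call is therefore Poisson with mean at least $b$. Thus $\mathsf{Search}$ succeeds by the end of this round with probability $1-o(1)$.

By (3) and Claim 4.6, its expected number of steps up to that time is $\lesssim T_{i-1}(\omega(u)/Z+V)/V\lesssim T_{i-1}$. For large $C_2$, Markov's inequality shows that it uses $T_i/2$ or more steps with probability $o(1)$. ∎

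*Completion of the proof of Theorem 4.2.* For a node $\tau$ that is not doomed, or that belongs to $\mathcal K$, define
$$W(\tau)=\sum_{\rho\text{ below }\tau}\frac{\operatorname{wd}(\rho)}{T'}+\sum_{\rho\in\mathcal K\text{ below }\tau}\widehat F(s(\rho)).$$
By (P2) and (P4) for the parts,
$$W(\text{root})\lesssim n\ell/T'+n+ZB^{2k}n/B^{a'}\le3n.\tag{5}$$
In an unfolding, each node contributes to $w(u)$ for at most one task $u$ for each value of $i$. Together with Claim 4.4, this gives
$$\omega(\tau,r)\lesssim B\,W(\tau)\qquad\text{if $\tau$ is live and not doomed.}\tag{6}$$

Call a live tuple *good* if it is not doomed and $W\le B^{a+1}U$ holds at it and at all its ancestors. Put $T=B^{2k+2}ZT'$, so that $T\ge B^{2k+1}T_r$. For a good $\tau$ we have $U(\tau)>0$, and (6) gives $\omega(\tau,r)=o(Z)\,U(\tau)$. Claims 4.6 and 4.7 now prove (P3).

Every $\tau\in\partial_S$ satisfies $U(\tau)\le W(\tau)/B^{a+1}$. Indeed, either it violates the inequality that defines goodness, or it belongs to $\mathcal K$ and $W(\tau)\ge Z\,U(\tau)$. Since $\partial_S$ is an antichain, (5) gives $\sum_{\partial_S}W\lesssim n$. Hence $\sum_{\partial_S}U\le n/B^a$.

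Finally, sum Claim 4.6 over the live tuples of one level below $\tau\in\partial_S$. Bound the waste by (6) for those that are not doomed, and by (4) for those that are. We get
$$\widehat t(\tau)\lesssim T_r\big(W(\tau)+\widehat U(\tau)\big)\lesssim T_rB^{2k}W(\tau).$$
Summing over $\partial_S$ proves (P4). ∎

*Proof of Theorem 1.1.* After the reduction of Claim 2.1, run the procedure of Lemma 3.1(4) at $b^4$ random indices. Then run $\mathsf{Find}_{[k]}(\text{root},n/b^4)$, with $a=1$, for every laminar family. Reject only if an appearance is found.

Suppose that the input is far from $\pi$-free and that the event in Lemma 3.1(5) holds. If at least $n/b^3$ points are lucky, the first stage succeeds with probability $1-o(1)$. Otherwise, at least $n/b^2-2n/b^3\ge n/b^3$ disjoint appearances consist of level-$D$ boxes. For the right family, (P1) gives $U(\text{root})\ge n/b^4>n/B$. The root is then good by (P4), and the second stage succeeds with probability $1-o(1)$ by (P3).

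The induction on $S$ has depth at most $k$. Each stage increases $a$ by $2k+3$ and contributes $a+2k+5$ to $c$. So $a=O(k^2)$ and $c=O(k^3)$, with absolute constants that do not depend on $r$. A step costs $\lesssim\ell$ queries, and the total is at most $B^{c+1}\ell^2$. Take $r\ge(c+1)/\eta$. ∎

## 5 The lower bound

Notation in this section is independent of Sections 3 and 4. Let $N$ be large and $\Lambda=\lceil\log^2N\rceil$. A probability is *negligible* if it is $N^{-\omega(1)}$.

### 5.1 Locks and narrow permutations

An *interval tree* on a finite ordered set $Y$ splits $Y$ recursively into two intervals, down to singletons. An injection $u:X\to Y$ between ordered sets is *$W$-narrow* if, for some interval tree, the preimage of every node is a union of at most $W$ intervals.

Narrowness of permutations is preserved by taking subpatterns: restrict the tree. It is also preserved by *inflation*, which replaces entries by blocks that are consecutive in position and value. If the blocks are narrow, attach their trees at the corresponding leaves.

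A *pair* consists of two injections $u_0,u_1:X\to Y$, called its *halves*. It is *balanced* if their images coincide, and $W$-narrow if one interval tree works for both. A query $(\delta,x)$ returns $u_\delta(x)$. A *collision* is an answer received from both halves.

**Definition 5.1.** A *lock* is a random balanced pair on fixed sets $X,Y$, with a random set of *marked* values, such that the expected unmarked fraction of the image is negligible. It is *$Q$-hard* if every adaptive algorithm that stops at its $(Q+1)$st distinct answer obtains a marked collision with negligible probability.

**Theorem 5.2.** *For each fixed $m\ge0$ there is a $(2\cdot12^m)$-narrow, $N^{2m-o(1)}$-hard lock with $\log|X|\le N^{m+4+o(1)}$.*

*Proof of Theorem 1.2.* Say *narrow* for $(4\cdot12^m)$-narrow. We show that every $\pi$ that is not narrow requires $(\log n)^{2m/(m+4)-o(1)}$ queries.

An *expression* for a permutation builds it by repeated inflation. It is a tree whose leaves are the entries and whose internal nodes are labeled by permutations of length at least $2$. Its *cost* is $(s,p)$, where $s$ is the greatest length of a non-narrow label and $p$ is the number of non-narrow labels of that length. Costs are compared lexicographically, and deleting entries cannot increase the cost.

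Take a cheapest expression for $\pi$, of cost $(s,p)$. Any permutation with a cheaper expression is $\pi$-free. Choose a lowest node with a non-narrow label of length $s$, and let $\nu$ be the block of $\pi$ that it represents. Write $\nu$ as a concatenation $\nu_0\nu_1$, where $\nu_0$ comes from the first child. Both $\nu_0$ and $\nu_1$ have expressions whose non-narrow labels are shorter than $s$.

Draw a lock from Theorem 5.2, and independent uniform bits $\xi(y)$. Order positions and values lexicographically. At position $(\delta,x,i)$, where $i$ indexes the entries of $\nu_\delta$, put the value
$$\big(y,\ \xi(y)\oplus\delta\,c(y),\ \nu_\delta(i)\big),\qquad y=u_\delta(x).$$
In a yes-instance, $c\equiv1$. In a no-instance, $c(y)=0$ exactly when $y$ is marked. Substitute this array for the block $\nu$ in $\pi$, and repeat every other entry of $\pi$ exactly $|X|$ times. The length is $k|X|$.

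In a yes-instance, the substituted array is an inflation of a narrow permutation by copies of $\nu_0$ and $\nu_1$. After removing repetitions, the whole array therefore has an expression cheaper than $(s,p)$. An appearance uses distinct values, so the instance is $\pi$-free.

In a no-instance, each marked value gives a copy of $\nu$. With probability $1-o(1)$ there are thus at least $|X|/2$ disjoint $\pi$-appearances.

Take the largest $N$ with $k|X|\le n$, and repeat entries as evenly as possible to reach length $n$. Yes-instances remain $\pi$-free, and no-instances are $\frac1{4k}$-far with probability $1-o(1)$. Until a marked collision occurs, the bits $\xi$ make the two distributions of answers identical. A tester therefore needs $N^{2m-o(1)}\ge(\log n)^{2m/(m+4)-o(1)}$ queries.

It remains to count. An interval tree on $[k]$ has a node of size between $k/3$ and $2k/3$. The preimage of a fixed interval under a random permutation is a uniformly random set of its size. So the fraction of $W$-narrow permutations is at most $k^2(k+1)^{2W}2^{-k/3}$, which is $2^{-\Omega(k)}$ for $W\le\sqrt k$. Taking $m=\Theta(\log k)$ proves the second assertion. For the first, take $m>8/\eta$ and let $\sigma_\eta$ be any permutation that is not narrow. ∎

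### 5.2 Layered constructions

We build pairs on lexicographically ordered strings, one *layer* at a time. A layer reads an input symbol and a current state, and produces an output symbol and a new state. Either symbol may be empty. Its rule may depend on the half and on the output so far. **Each output prefix uses an independent copy of the layer's random data.** There is one initial state and one final state.

**Observation 5.3.** *Suppose that there are at most $c$ states, and that for each half and each output prefix the layer is injective on the combinations of state and symbol that occur. Suppose also that, for each output prefix, the maps from input to output symbols are $W$-narrow with a common interval tree. Then the construction is a $cW$-narrow pair.*

*Proof.* An output prefix and a state determine the input prefix. So each half is injective, and each output prefix has at most $c$ preimages. Attach the interval trees of successive layers at the leaves of the preceding ones. For any node, each of these preimages contributes at most $W$ intervals. ∎

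Fix a $W$-narrow, $Q$-hard lock, with $W\ge2$ and $1\le Q\le N^{O(1)}$. Put
$$q=\lfloor N^2Q/\Lambda\rfloor,\qquad T=\lceil N^3\sqrt Q\,\rceil .$$
We will construct a $12W$-narrow, $\lfloor q/2\rfloor$-hard lock.

**Phases.** A *phase* reads a string in $[T]^T$. Its random data are all independent:

* uniform $a(z),e(z)\in[T]$ for each string $z\in[T]^{<T}$;
* bits $\alpha(y)$ and $\beta(y)$, with means $1/N$ and $1/N^2$, for each $y\in[T]^T$.

The input starts in *host* mode. Let $z$ be the output of the phase so far and $x$ the next input digit.

* A host outputs $x$, unless $x=a(z)$. In that case it outputs $e(z)$ and becomes a *guest*, which we say is *born* at $z$.
* A guest outputs $x$, unless $x=e(z)$. In that case it outputs $T+x$ and becomes *free*.
* A free input outputs $x$.

Call $y\in[T]^T$ *resident* if $y_j\ne a(y_{<j})$ for all $j$, that is, if some input ends at $y$ as a host. An *entry* of $y$ is a $j$ with $y_j=e(y_{<j})$. If a resident $y$ has an entry, exactly one input ends at $y$ as a guest, namely one born at the last entry. If it has no entry, none does.

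A resident $y$ is a *merger* if it has an entry and $\alpha(y)=1$. It is a *ghost* if it has no entry and $\beta(y)=1$.

An input also has a *role*, primary or secondary. The phase ends by outputting a tag. Away from mergers the role is unchanged, and the tag is $0$ for a host and $1$ otherwise. At a merger the rule is as follows.

| Input | Tag | New role |
|---|---|---|
| primary host | 0 | primary |
| primary guest | 0 | secondary |
| secondary host | 2 | primary |
| secondary guest | 3 | primary |

**Rounds.** A *round* starts in the primary role and runs $N$ phases, treating the two halves identically. The *trail* of an output prefix consists of the completed phases of the current round after the last tag $2$ or $3$, if there is one. The prefix is *armed* if a phase on its trail ended at a merger or a ghost.

Fix the input before the round. By induction on the phases, each reachable output prefix is reached by exactly one primary input, and it is reached by a secondary input exactly when its trail contains a merger.

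After the phases, half $\delta$ applies half $\delta$ of a fresh copy of the given lock. It then outputs the bit
$$\xi\oplus[\text{secondary}]\oplus\delta\cdot[\text{the prefix is armed and the lock's answer is marked}],\tag{7}$$
where $\xi$ is a fresh uniform bit for the output so far. This ends the round.

Let $\mathcal Z$ be the distribution of the pair formed by $N\Lambda$ consecutive rounds. Let $\mathcal R$ be the same distribution with $\beta\equiv0$. There are six states, and each digit map of a phase differs from the identity in at most one place. By Observation 5.3, these pairs are $6W$-narrow.

**Claim 5.4.** *Every pair from $\mathcal R$ is balanced. For a pair from $\mathcal Z$, a uniformly random input to either half is mapped into both images with negligible probability.*

*Proof.* In $\mathcal R$, an armed prefix is reached in both roles, so both halves produce both values of (7). At an unarmed prefix, (7) does not depend on the half. Since the lock is balanced, so is the pair.

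In $\mathcal Z$, an input ends each phase, independently, at a merger with probability at most $1/N$, and at a ghost with probability $(1-1/T)^{2T}/N^2=\Theta(N^{-2})$. So with probability $\Omega(1/N)$, a round has a ghost, no merger and a marked answer. The other half then never produces the same bit (7). The probability that this happens in none of the $N\Lambda$ rounds is $e^{-\Omega(\Lambda)}$. ∎

### 5.3 Ghosts are hard to detect

**Lemma 5.5.** *An algorithm making $q$ queries in total distinguishes a family of independent samples of $\mathcal R$ from a family of independent samples of $\mathcal Z$ with advantage $o(1)$.*

Put $P=N^2/\Lambda$ and $q'=qN^2\Lambda$. Then $P=o(N^2)$ and $q'=o(T^2)$. We reduce to a game on independent phases, with three operations.

* A *probe* runs a chosen string through a phase and reveals its modes and output. It reveals $a(z)$ and $e(z)$ at every $z$ where the input is born or reads a digit as a guest. Such a $z$ becomes *exposed*. If the input ends at $y$ as a guest, the probe also reveals $\alpha(y)$.
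* A *read* of a string $y$ at which a probe has ended as a host returns one bit: whether $y$ is a merger or a ghost.
* *Opening* a phase reveals all of $a,e,\alpha$. No phase may be both opened and read.

The first read in a phase is *initial*. Reads of other strings in that phase are *subsequent*. A player may make $q'$ probes, $PN$ initial reads and $P$ subsequent reads.

**Claim 5.6.** *A player can simulate the algorithm of Lemma 5.5, except with negligible probability.*

*Proof.* The player generates the locks itself. It passes a primary input through a phase by a probe, which determines the tag and the new role. For a secondary input it opens the phase. This uses at most $q'$ probes.

The bit (7) is uniform on the first arrival at an output prefix. On later arrivals it follows from the first answer and the roles, unless there is a marked collision in this copy of the lock. In that case the player must learn whether the prefix is armed. For a secondary input it is. For a primary input, the player goes along the trail from its start and reads each phase that ended in host mode, stopping at the first positive answer.

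Only phases with an unarmed prefix are read, and only phases with an armed prefix are opened. Each trail needs at most $N$ reads, and at most one new subsequent read. Indeed, once a new read is made, no later phase of the trail has been read before, since reading it would have required this read.

It remains to bound the number of lock copies with a marked collision. At most $qN\Lambda=N^{O(1)}$ copies are visited. Until the first marked collision in a copy, all answers can be simulated from queries to that copy without knowing its marks. So, except with negligible probability, each copy with a marked collision has given more than $Q$ distinct answers.

The prefixes of the $q$ outputs form a forest with at most $q$ leaves, and each such copy is a node with more than $Q$ children. There are at most $q/Q\le P$ such nodes. ∎

**Claim 5.7.** *A player distinguishes $\beta\equiv0$ from random $\beta$ with advantage $o(1)$.*

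*Proof.* We may ignore a phase once it is opened. An initial read of $y$ is *eligible* if at most $T/2$ proper prefixes of $y$ are exposed. It *fires* if it is eligible, $y$ has no entry, and $\beta(y)=1$. We compare four games.

* $G_0$ is the game with random $\beta$.
* In $G_1$, ghosts are ignored except at reads that fire.
* In $G_2$, there are no ghosts. When a read of $y$ fires, choose a uniform unexposed proper prefix $z^*=y_{<j}$. Before answering, overwrite $e(z^*)$ by $y_j$ and $\alpha(y)$ by $1$.
* $G_3$ is the game with $\beta\equiv0$.

*Near births.* A string is *reached* if it is empty or some probe has arrived at it in host mode. A birth at an unexposed $z$ is *near* if $z$ extends a previously reached string by at most three digits.

In $G_1$, the expected number of near births is $O(q'/T)$. To see this, note that a probe has at most four opportunities for a near birth, starting at its last previously reached prefix. At an unexposed $z$, the value $a(z)$ is uniform among the digits that do not lead to reached children. If $z$ has at most $T/2$ reached children, the birth probability is at most $2/T$. Only $O(q'/T)$ strings ever have more reached children, and each becomes exposed only once.

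*From $G_0$ to $G_1$.* The probability that some subsequent read has $\beta=1$ is at most $P/N^2$. Otherwise the games differ only at an ineligible initial read of a string $y$ with no entry.

No guest has passed through a prefix of such a $y$, so more than $T/2$ of its prefixes were exposed by births. At least $T/4-1$ consecutive pairs of these prefixes differ in length by at most three. In each such pair, the later birth was near. So there were $\Omega(T)$ near births, which has probability $O(q'/T^2)=o(1)$.

*From $G_1$ to $G_2$.* Use the same randomness in both games, choosing $z^*$ in $G_1$ as well but ignoring it. A read that fires is positive in both. Its string $y$ originally had no entry, so no guest born above $z^*$ can arrive at $z^*$, and only a guest born at $z^*$ can end at $y$. The answers therefore agree until one of two events occurs in a phase that fired:

1. a probe is born at $z^*$;
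2. a subsequent read is made at a $y'$ with $\alpha(y')=1$, where no probe has revealed $\alpha(y')$.

If a probe has revealed $\alpha(y')$, then $y'$ has a known entry, and the answers to its read agree.

We bound the first event in $G_1$. There $z^*$ is uniform among at least $T/2$ reached, unexposed strings, independently of later answers. The first birth at any of these strings is near. So the event has probability $O(q'/T^2)$.

For the second event, condition on the answers before an eligible initial read of $y$. We may assume that $y$ has no exposed entry, since otherwise the read cannot fire. Let $h\ge T/2$ be the number of unexposed proper prefixes of $y$. Their values of $e$ are independent and uniform, and $\alpha(y)$ is independent of them with mean $1/N$. The possible overwriting multiplies the probability of the data $(a,e,\alpha)$ by
$$\begin{cases}1-N^{-2}&\text{if $y$ has no entry},\\[2pt] 1+\dfrac{T-1}{hN}\le1+\dfrac2N&\text{if $y$ has exactly one entry and }\alpha(y)=1,\\[6pt] 1&\text{otherwise.}\end{cases}\tag{8}$$
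In the middle case, the data that can be overwritten to the given data have $(T-1)N$ times its probability, and they are so overwritten with probability $1/(hN^2)$.

Given the resulting data, the read thus fired with probability at most $2/N$. The rest of $G_2$ depends only on these data, and not on whether the read fired. In $G_2$, the expected number of subsequent reads with a previously unrevealed $\alpha=1$ is at most $P/N$. So the second event has probability at most $2P/N^2=o(1)$.

*From $G_2$ to $G_3$.* The middle case of (8) has original probability at most $1/N$. Hence the $\chi^2$-divergence of the new data from the old, and so their Kullback–Leibler divergence, is at most $N^{-4}+4N^{-3}\le5N^{-3}$.

For the analysis, append the data of a phase to the transcript at its initial read. All other conditional distributions are the same in the two games. By the chain rule, the total divergence is at most $PN\cdot5N^{-3}=o(1)$. Pinsker's inequality completes the proof. ∎

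Claims 5.6 and 5.7 prove Lemma 5.5.

### 5.4 A harder lock

A *switch* with *key* $s\in\{0,1\}$ is the following pair. Draw $v$ from $\mathcal R$ if $s=0$, and from $\mathcal Z$ if $s=1$. For each possible output $y$ of $v$, independently draw $v^y$ from $\mathcal Z$ if $y$ lies in both images of $v$, and from $\mathcal R$ otherwise. Half $\delta$ maps $(\sigma,x,x')$, where $\sigma\in\{0,1\}$, to
$$\big(y,\ y',\ \xi(y,y')\oplus\sigma\oplus\delta\varphi\big),\qquad y=v_{\sigma\oplus\delta}(x),\quad y'=v^y_\sigma(x').$$
Here the $\xi(y,y')$ are independent uniform bits, and $\varphi=\varphi(y,y')$ indicates that $y'$ lies in both images of $v^y$. Note that colliding inputs with first bits $\sigma,\sigma'$ satisfy $\sigma\oplus\sigma'=\varphi$.

**Claim 5.8.** *A switch is balanced, and a uniformly random input has $\varphi=s$ except with negligible probability. With $q$ queries to independent switches that share a uniform key, the key can be guessed with probability at most $1/2+o(1)$.*

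*Proof.* Take an input $(\sigma,x,x')$ to half $0$. If $\varphi=1$, a colliding input is obtained by flipping $\sigma$, keeping $x$, and taking the preimage of $y'$ under the other half of $v^y$. If $\varphi=0$, then $v^y$ is unbalanced, so $y$ lies in both images of $v$. We then keep $\sigma$ and $x'$, and take the preimage of $y$ under the other half of $v$. This proves balance. The assertion about $\varphi$ follows from Claim 5.4.

For the last assertion, consider the hybrid in which $v$ and all the $v^y$ are drawn from $\mathcal Z$. It differs from key $0$ only in the distribution of $v$, so Lemma 5.5 applies.

The hybrid differs from key $1$ only in the pairs $v^y$ with $y$ in exactly one image of $v$. We can simulate the switch using only queries to these pairs. The last bit requires knowledge of $\varphi$ only when both halves of the switch have reached the same $(y,y')$. All inputs reaching such a $y$ have the same $\sigma\oplus\delta$. Inputs to different halves therefore used different halves of $v^y$, which shows that $\varphi=1$. So Lemma 5.5 applies again. ∎

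*Proof of Theorem 5.2.* The new lock consists of $\Lambda$ consecutive switches. Choose independent uniform keys $s_1,\dots,s_\Lambda$, and give key $s_i$ to every copy of the $i$th switch. Mark an output if $\varphi=s_i$ at the $i$th switch for every $i$. By Claim 5.8 this is a lock, and by Observation 5.3 it is $12W$-narrow.

The two inputs of a marked collision reveal all the keys. We bound the probability of guessing them by the standard direct product argument for decision trees [NRS99, Sha03]. An algorithm with $q$ queries makes at most $q$ queries to each of the $\Lambda$ independent families of switches. Let $p_i$ be the best probability of guessing $s_i$, given the answers so far from family $i$ and its remaining budget.

The families stay independent conditioned on the answers. A query to family $i$ changes only $p_i$, and does not increase it in expectation. Thus $\prod_ip_i$ is a supermartingale, and all the keys are guessed with probability at most $(2/3)^\Lambda$.

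An algorithm can guess by choosing one of its at most $q$ collisions at random. So it obtains a marked collision with probability at most $q(2/3)^\Lambda$, which is negligible. Each answer arises from at most two distinct queries, so the new lock is $\lfloor q/2\rfloor$-hard.

To start the induction, take $X=Y=\{0,\dots,2^\Lambda-1\}$. Let the halves be independent uniform cyclic shifts, and mark every value. This lock is $2$-narrow and $1$-hard.

After $m$ iterations the lock is $(2\cdot12^m)$-narrow and $Q_m$-hard, where $N^{2m-o(1)}\le Q_m\le N^{2m}$. The next iteration uses $T=O(N^{m+3})$. The logarithm $d_m$ of the domain size satisfies
$$d_0=\Lambda,\qquad d_{m+1}=\Lambda\big(1+2N\Lambda\,(NT\log T+d_m)\big).$$
Hence $d_m\le N^{m+4+o(1)}$. ∎
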